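\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\Dstar}{\mathsf{D}^{\times}}
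\newcommand{\an}{\mathrm{an}}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gr}{gr}

\title{Removable singularities and uniform $p$-adic hyperbolicity\\ for Shimura varieties and period images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Shimura variety or a geometric period image with neat level, and let $p$ be any prime. We strengthen the $p$-adic Borel extension theorem of Bakker, Oswal, Shankar and Yao in two ways. First, bounded rigid-analytic maps to $X$ extend across sets much larger than a puncture. Every compact set without uniformly perfect subsets is removable, and so is every compact set of sufficiently small Hausdorff dimension. Drinfeld's upper half plane shows that a uniformly perfect set need not be removable. For Shimura varieties, the admissible dimension tends to infinity with the level at $p$. Second, all maps from punctured polydiscs to $X$, bounded or not, extend to the Baily--Borel compactification with one Lipschitz constant. In particular, the Cherry--Kobayashi semi-distance on $X$ is a distance. The main tool is a uniform unipotence theorem for de Rham local systems on an annulus with arbitrarily many holes.
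\end{abstract}

\section{Introduction}

This paper asks which singularities of a rigid-analytic map to a Shimura variety, or to a geometric period image, are removable. Write $\sD$ for the rigid-analytic closed unit disc and $\Dstar=\sD\setminus\{0\}$. Borel \cite{Bor} proved that a holomorphic map from a punctured polydisc to a Shimura variety of torsion-free level extends to the Baily--Borel compactification. Bakker, Oswal, Shankar and Yao found the following $p$-adic version.

\begin{theorem*}[{\cite[Theorem 1.1]{BOSY}}]
Let $X$ be a Shimura variety or a geometric period image with torsion-free level, let $p$ be large, and let $f:(\Dstar)^a\times\sD^b\to X^\an$ be defined over a discretely valued $p$-adic field. In the Shimura case, $f$ extends to $\sD^{a+b}\to X^{\BB,\an}$. In the period image case, $f$ extends to $\sD^{a+b}\to X^\an$ if its image meets the good reduction locus.
\end{theorem*}

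We replace the puncture by a compact set, which may be uncountable and of positive Hausdorff dimension, and we make the extension uniform in $f$.

Throughout, $X$ is a Shimura variety of neat level or a geometric period image with neat monodromy, as in \cite[\S2]{BOSY}. The prime $p$ is arbitrary, $K$ is a finite extension of $\Q_p$ containing the field of definition of $X$, and $C$ is any complete algebraically closed extension of $K$, with $|p|=1/p$. We fix a projective embedding of $X^\BB$ over $K$ and write $d$ for the projective distance. For $\lambda>1$, a nonempty compact set $P\subset C$ is \emph{$\lambda$-uniformly perfect} if there is $s_0>0$ such that $P$ meets
\[\{z: s/\lambda\le|z-x|\le s\}\qquad\text{for all }x\in P\text{ and }0<s\le s_0.\]
Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $E_1,\dots,E_m\subset\sD(C)$ be compact sets, possibly empty, and let
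\[f:(\sD\setminus E_1)\times\dots\times(\sD\setminus E_m)\to X_C^\an\]
be a rigid-analytic map.
\begin{enumerate}
\item Suppose that $E_i\subset\{0\}$ for all $i$. Then $f$ extends to $\sD^m\to X_C^{\BB,\an}$, and
\[d(f(z),f(z'))\le c\max_i|z_i-z_i'|\]
for a constant $c$ depending only on $X/K$ and the embedding.
\item For every quasi-compact open $X_0\subset X_K^\an$ there is $\lambda>1$ with the following property. If $f$ takes values in $X_0$ and no $E_i$ contains a $\lambda$-uniformly perfect set, then $f$ extends to $\sD^m\to X_C^\an$. The condition on $E_i$ holds whenever its Hausdorff dimension is less than $\log2/\log\lambda$.
\end{enumerate}
\end{theorem}

If $X$ is proper we may take $X_0=X_K^\an$. For Shimura varieties the constant $\lambda$ tends to $1$ with the level at $p$. Let $\bV$ be the $\Z_p$-local system attached to the adjoint representation.

\begin{theorem}\label{thm:level}
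Let $X$ be a Shimura variety, $X_0\subset X_K^\an$ a quasi-compact open, and $\lambda>1$ arbitrary. There is $n$ such that Theorem \ref{thm:main}(2) holds with this $\lambda$ for all $f$ such that $f^*\bV/p^n$ is constant. In particular, for a compact Shimura variety, any given compact set of finite Hausdorff dimension is removable once the level at $p$ is deep enough.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item It is false that every compact set is removable, even for proper $X$. Take a Shimura curve attached to an indefinite quaternion algebra over $\Q$ ramified at $p$, with level maximal at $p$. Its components are quotients of $\PP^1\setminus\PP^1(\Q_p)$ by cocompact lattices \cite{Dri}. The resulting map $\sD\setminus\Z_p\to X^\an$ does not extend, because its fibers accumulate at every point of $\Z_p$. The set $\Z_p$ is $p$-uniformly perfect and has dimension $1$.
\item The set $X_0$ cannot be omitted from (2), even for countable $E_1$ and with $X^\BB$ as target. A component of the modular curve of full level $5$ is $\PP^1$ minus the cusps. Take $f=\prod_{k\ge1}(1-p^k/z)$, and let $E_1$ consist of $0$ and the preimages of the cusps.
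\item The good reduction locus is quasi-compact, and by \cite[Theorem 3.2]{BOSY} a punctured disc that meets it lies in it. If $f$ is defined over a complete field $F$ whose algebraic closure is dense in $C$, then so is its extension, by uniqueness and Galois descent. So Theorem \ref{thm:main} recovers both parts of the theorem quoted above.
\item We do not determine the best $\lambda$ at a fixed level. In particular, we do not know whether $\lambda=p$ works for all compact Shimura varieties.
\end{enumerate}
\end{remark}

\subsection{Other results}

Theorem \ref{thm:main}(1) comes from the case $\rho=0$ of a Schwarz lemma for annuli.

\begin{theorem}\label{thm:annulus}
There is a constant $c$, depending only on $X/K$ and the embedding, such that every rigid-analytic map $f:\{z\ne0:\rho\le|z|\le1\}\to X_C^\an$ satisfies
\[d(f(z),f(z'))\le c\max\bigl(|z-z'|,\ \rho\,|z^{-1}-z'^{-1}|\bigr).\]
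\end{theorem}

Cherry \cite{Che} defined a semi-distance on $X(C)$ by chains of analytic discs. By Theorem \ref{thm:annulus} it is at least $d/c$, so it separates points. This is a $p$-adic form of the hyperbolic embedding of $X$ in $X^\BB$.

The proofs use only the structure isolated in Definition \ref{def:datum}. Hence Theorems \ref{thm:main} and \ref{thm:annulus} also hold, with $X^\BB=X$, for every smooth projective variety $X/K$ carrying a de Rham $\Z_p$-local system with ample Griffiths bundle; compare \cite[Theorem 1.4]{BOSY}.

\subsection{Outline of proof}

A puncture is surrounded by an annulus of infinite modulus, and one may shrink the disc as much as the given map requires. Near a Cantor set there may only be annuli of bounded modulus, and these may contain further singular points. So we need an estimate on annuli that is independent of the map and survives the removal of any number of discs.

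The dual $\cN$ of the Griffiths bundle is the first step of the Hodge--Tate filtration of a local system $\bL$, and the lattice $\bL$ gives it a norm. We construct a section of $f^*\cN$ of norm identically $1$. It provides homogeneous coordinates for $f$ that are bounded above and below by constants independent of $f$, and the estimate then follows from Laurent expansions.

To construct the section, we first make $\bL/p^n$ constant by L\"utkebohmert's theorem. Over a part of the Fargues--Fontaine curve, $\bL$ then becomes a $q$-difference equation close to the trivial one. We conjugate this equation so that it involves only $Z^{p}$, then only $Z^{p^2}$, and so on. Each step needs the eigenvalues of the constant term to be closer to $1$ than before. Frobenius and the de Rham condition give two opposing maximum principles for these eigenvalues, and together they provide the required bound. In the limit the equation is constant and unipotent.

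The same argument applies when the annulus has holes whose rims have images of diameter at most a fixed $\eps$, since the equation can then be extended across the holes. Its conclusion is that the middle of the annulus has image of diameter at most the \emph{same} $\eps$. It follows that the singular points not enclosed by such a rim form a uniformly perfect set, if there are any.

\subsection{Previous work}

Before \cite{BOSY}, the $p$-adic Borel theorem was proved for Shimura varieties of abelian type in \cite{OSZ}. Cherry's semi-distance is studied for curves and abelian varieties in \cite{Che}, and in residue characteristic zero in \cite{RV}. Okuyama \cite{Oku} deduces a big Picard theorem from a normality hypothesis. Over the complex numbers, Nishino \cite{Nis} showed that compact sets of capacity zero are removable for maps to compact curves of genus at least two, and J\"arvi \cite{Jar} treated certain sets of positive capacity.

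Several of our techniques have known origins. The Hodge--Tate integral structure on the Hodge bundle is used in \cite{Sch15,PS}. Section \ref{sec:circle} is a Tate--Sen decompletion, and the module $\cE$ there is a geometric analogue of Berger's $N_\dR$ \cite{Ber}. The iteration in Section \ref{sec:unip} is modelled on the use of Frobenius antecedents in \cite{CM}. Monodromy theorems for de Rham local systems over discretely valued fields are proved in \cite{Shi,DMY,Du}, and Proposition \ref{prop:small} is close in spirit to \cite{Shi}. We do not use these theorems. The reduction to resolutions of strata follows \cite{BOSY}.

\subsection{Organization of the paper}

Section \ref{sec:setup} collects the geometric input and the period rings. Sections \ref{sec:circle} and \ref{sec:unip} prove the unipotence theorem. Section \ref{sec:small} supplies the isomorphisms used to fill holes. Section \ref{sec:holes} proves the estimates on annuli, including Theorem \ref{thm:annulus}. We remove singularities in dimension one in Section \ref{sec:one}, and in all dimensions in Section \ref{sec:higher}.

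\section{Notation and setup}\label{sec:setup}

\subsection{Discs and annuli}

Radii of discs lie in $|C^\times|$, and norms of vectors and matrices are maximum norms. The projective distance is $d(x,y)=|x\wedge y|/|x||y|$. It is ultrametric and at most $1$. Two points at distance less than $1$ lie in the same residue disc, where $d$ is the usual distance in suitable affine coordinates bounded by $1$. Morphisms of projective varieties are Lipschitz. Diameters are measured on $C$-points. For rational $\ell\ge0$ put
\[A[\ell]=\{p^{-\ell}\le|z|\le p^{\ell}\},\qquad T=A[0].\]

Let $U$ be the complement of finitely many disjoint open discs in a closed disc or annulus $A$. A function $g$ on $U$ has a Mittag-Leffler decomposition $g=g_0+\sum g_i$ \cite[\S2.2]{FvdP}. Here $g_0\in\cO(A)$ satisfies $|g_0|\le|g|$. The principal part $g_i$ is analytic outside the $i$th disc and vanishes at $\infty$. It is bounded by the norm of $g-a$ at the Gauss point of that disc, for any constant $a$.

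\begin{lemma}\label{lem:riemann}
Let $D$ be a closed disc, $E\subset D(C)$ a compact set, and $V$ a reduced affinoid. Every bounded function $g$ on $(D\setminus E)\times V$ extends to $D\times V$.
\end{lemma}
\begin{proof}
Cover $E$ by finitely many open discs of radius $\delta$ centered in $E$, and decompose $g$ with coefficients in $\cO(V)$. The principal parts are at most $|g|\delta/\mathrm{dist}(z,E)$ at $z$. As $\delta\to0$, the functions $g_0$ therefore converge on $D\times V$ to an extension of $g$.
\end{proof}

\begin{theorem}[{\cite{Lut}, \cite[Theorem 2.4.3]{Ram}}]\label{thm:lut}
For every $h$ there is $\ell(h)$ such that, for all $\ell$, every finite \'etale cover of $A[\ell+\ell(h)]$ of degree at most $h$ is over $A[\ell]$ a disjoint union of covers $z\mapsto z^i$.
\end{theorem}

The constant can be taken independent of $C$, since countably many such fields embed in a common one.

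\subsection{Shimura varieties and period images}

We use the functor $D_{\dR,\log}$ of \cite[Theorems 3.2.7 and 3.2.12]{DLLZ}. On de Rham local systems with unipotent geometric monodromy along a normal crossings boundary, it is a tensor functor to filtered logarithmic flat bundles and it commutes with pullback. For these local systems the comparison map over $\cO\bB_{\dR,\log}$ is a filtered isomorphism.

\begin{definition}\label{def:datum}
A \emph{Hodge datum} over $K$ consists of the following.
\begin{enumerate}
\item A smooth, projective, geometrically connected $\bar S$ and a nonconstant morphism $\pi:\bar S\to\PP^N$ with geometrically connected fibers.
\item An open $X'\subset\pi(\bar S)$ such that $S=\pi^{-1}(X')$ is the complement of a normal crossings divisor.
\item A $\Z_p$-local system $\bL$ of rank $r$ on $X'$ whose pullback to $S$ is de Rham, with unipotent geometric monodromy at the boundary. The filtration of $\cV=D_{\dR,\log}(\bL|_S)$ has jumps in $[-w,0]$, and $\cN=\gr^{-w}\cV$ is a line bundle.
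\item An isomorphism $\cN^{\otimes e}\cong\pi^*\cO(-1)$ for some $e\ge1$.
\end{enumerate}
For a local section $\sigma$ of $\cN$, we write $\psi(\sigma)$ for the image of $\sigma^{\otimes e}$ in $\cO^{N+1}$. Where $\sigma\ne0$, it is a vector of homogeneous coordinates for $\pi$.
\end{definition}

\begin{lemma}\label{lem:data}
After a finite extension of $K$, there are finitely many Hodge data with finite maps $\pi(\bar S)\to X^\BB$, under which $X'$ is the preimage of $X$, such that every nonconstant map from a smooth connected rigid curve over $C$ to $X$ lifts to one of the varieties $S$. In the Shimura case, $S=X'$ runs through the components of $X$, and the Kodaira--Spencer map $T_S\to\mathcal{H}om(F^{1-w}\cV,\cN)$ is injective on fibers.
\end{lemma}
\begin{proof}
Let $\bV$ be the natural $\Z_p$-local system on $X$. By \cite[\S9.2]{BOSY}, which rests on \cite{BFMT,DLLZ}, there is a resolution of $X$ on which $\bV$ is de Rham, with a log smooth compactification $\bar S_{\rm top}\to X^\BB$ such that a power of the Griffiths bundle $\bigotimes_i\det F^iD_{\dR,\log}(\bV)$ is the pullback of an ample bundle $L$ on $X^\BB$.

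Let $Z\subset X$ be a geometrically integral closed subvariety of positive dimension. Choose a projective resolution $S\to Z$ and a log smooth compactification $\bar S\to X^\BB$. The local system $\bV|_S$ is de Rham at classical points, hence de Rham \cite{LZ}. Its boundary monodromy is quasi-unipotent, hence unipotent by neatness. Some log smooth alteration of $\bar S$ maps to $\bar S_{\rm top}$ over $X^\BB$. A power of the Griffiths bundle of $\bar S$ agrees with $L$ on this alteration. Taking norms, the two agree on $\bar S$ up to torsion.

Let $\pi$ be the Stein factorization of $\bar S\to X^\BB$, embedded by a sufficiently divisible power of $L$. Let $\bL$ be a suitable Tate twist of the dual of $\bigotimes_i\bigwedge^{\mathrm{rk}F^i}\bV$. Then $\cN$ is dual to the Griffiths bundle, and we have a Hodge datum.

A map from a smooth connected curve to $Z$ lifts to $S$ unless its image lies in the locus over which $S\to Z$ is not an isomorphism. Noetherian induction gives the first claim. In the Shimura case no resolution is needed. The local period map of the hyperplane $F^{1-w}\cV$ is then the Borel embedding followed by a projective embedding of the flag variety, so it is an immersion.
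\end{proof}

\subsection{Period rings}

We use the notation of \cite{FF,Sch13}. Let $\varpi=p^\flat$, let $q\in A_{\inf}$ be the Teichm\"uller lift of $(1,\zeta_p,\zeta_{p^2},\dots)$, and put $\mu=q-1$ and $t=\log q$. The element $\xi=\mu/(q^{1/p}-1)$ generates the kernel of $\theta:A_{\inf}\to\cO_C$.

A rank one point of $\mathrm{Spa}A_{\inf}\setminus\{p[\varpi]=0\}$, normalized by $|p|=1/p$, has a radius $\kappa$ defined by $|[\varpi]|=p^{-\kappa}$. The Gauss norm of radius $\kappa$ is $|\sum[x_i]p^i|_\kappa=\sup|x_i|^\kappa p^{-i}$. It satisfies $|\varphi h|_{\kappa/p}=|h|_\kappa$. Put $\kappa_1=4/3$ and $\kappa_2=5/3$, so that
\[1/p<\kappa_1/p<\kappa_2/p<1<\kappa_1<\kappa_2<p.\]
Let $I$ be the affinoid $\kappa_1/p\le\kappa\le\kappa_2$. For rational $s\in[2,3]$, let $J_s\subset I$ be the affinoid $|\xi|\ge p^{-s}$, and let $y_s$ be the Gauss point of the disc $|\xi|\le p^{-s}$. Write $B_I\subset B_{J_s}$ for the rings of functions, with their spectral norms.

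The ring $B_I[1/\xi]$ is dense in $B_{J_s}$, whose norm is the maximum of $|\cdot|_{\kappa_1/p}$, $|\cdot|_{\kappa_2}$ and $|\cdot|_{y_s}$. For $h\in B_I$, the function $\log|h|_\kappa$ is convex in $\kappa$, its interior breaks are the radii of the zeros of $h$, and
\begin{equation}\label{eq:max}
|\theta h|\le|h|_{y_s}\le|h|_1.
\end{equation}
In particular $B_I\to B_{J_s}$ is isometric. Every $a\in C$ has a lift $\tilde a=p^i[x]\in B_I$ with $|\tilde a|_{y_s}=|a|$ and $|\tilde a|\le p|a|$.

On $I$ we have $|q^{1/p}-1|=p^{-\kappa/(p-1)}$ and $|\xi|\le p^{-\min(1,\kappa)}$. The last inequality is an equality if $\kappa\ne1$, and also for $|\cdot|_1$. We deduce three estimates.
\begin{itemize}
\item For $k\in\Z[1/p]\setminus\Z$, we have $|q^k-1|\ge p^{-2}$ everywhere on $I$.
\item For $k\in\Z$ put $k_q=(q^k-1)/\mu$. Since $|\mu|\le p^{-\kappa_1/(p-1)}$, the binomial formula gives $|k_q/k-1|\le p^{(1-\kappa_1)/(p-1)}<1$ for $k\ne0$. Hence $|k_q-i_q|=|k-i|$ everywhere on $I$.
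\item The minimum of $|\mu|$ on $J_s$ is $\mu_s:=|\mu|_{y_s}=p^{-s-1/(p-1)}\ge p^{-4}$, and $|\mu|_1\ge p\mu_s$.
\end{itemize}

Let $*$ denote $I$, $J_s$, or a circle $\kappa=\text{const}$. On pro-\'etale sites, let $\bB_*^+$ be the $p$-adic completion of $\mathbb{A}_{\inf}\otimes_{A_{\inf}}B_*^\circ$, and let $\bB_*=\bB_*^+[1/p]$. The sheaf $\bB_*^+/p$ is a filtered colimit of finite sums of quotients of $\hO^{\flat+}$ by principal ideals of $\cO_{C^\flat}$. So its higher cohomology on affinoid perfectoids is almost zero \cite[\S\S4--5]{Sch13}. The sheaf $\bB_I$ is the usual relative period sheaf. On an affinoid perfectoid, a locally free $\bB_I$-module of finite rank is a direct summand of a finite free one \cite[Theorem 5.2.8 and Proposition 19.5.3]{SW}.

A subscript $\infty$ denotes the perfectoid cover obtained by adjoining $z^{1/p^\infty}$. Put $Z=[z^\flat]$. Then $\bB_*(A[\ell]_\infty)$ is the ring of convergent series
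\[\sum_{k\in\Z[1/p]}h_kZ^k\quad(h_k\in B_*),\qquad\text{with norm }\ \sup_k\bigl|h_k[\varpi]^{-\ell|k|_\infty}\bigr|,\]
where $|k|_\infty$ is the real absolute value. A generator $\gamma$ of the Galois group acts by $Z^k\mapsto q^kZ^k$. We put $\nabla_q=(\gamma-1)/\mu$.

\subsection{De Rham pairs}

\begin{definition}
A \emph{de Rham pair} on a smooth rigid curve over $C$ is a $\Z_p$-local system $\bL$ together with a $\bB_\dR^+$-lattice $\Xi$ such that $\bM\subset\Xi\subset\xi^{-w}\bM$ for some $w$, where $\bM=\bL\otimes\bB_\dR^+$. We require that $\Xi/\xi\Xi$, and the graded pieces of the filtration induced by the $\bM\cap\xi^i\Xi$ on $\bM/\xi\bM$, have the form $\cG\otimes\hO$ for analytic vector bundles $\cG$.

The \emph{module} of the pair is the sheaf $\cF$ of sections of $\xi^{-w}\bL\otimes\bB_I$ that lie in $\Xi$. It is locally free over $\bB_I$, and $\cF\otimes\bB_{J_s}=\bL\otimes\bB_{J_s}$.
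\end{definition}

For a de Rham local system over $K$ whose flat bundle $\cV$ has jumps in $[-w,0]$, the lattice $\Xi=(\cV\otimes\cO\bB_\dR^+)^{\nabla=0}$ has these properties \cite[Theorem 7.6 and Proposition 7.9]{Sch13}. Its pullback to any smooth curve over $C$ is a de Rham pair. For a Hodge datum, $\theta:\xi^w\Xi\to\bM/\xi\bM$ factors as
\[\xi^w\Xi\twoheadrightarrow\cV\otimes\hO\twoheadrightarrow\cN\otimes\hO\hookrightarrow\bL\otimes\hO.\]
The lattice $\bL$ thus gives a norm $\|\cdot\|$ on $\cN|_S$. We also fix a model metric on $\cV$ over $\bar S$.

\begin{lemma}\label{lem:bounded}
For a Hodge datum there is $c_0\ge1$ such that the following hold for all $C$ and $x\in S(C)$.
\begin{enumerate}
\item Every $\bar v\in\cV_x$ lifts to some $v\in\xi^w\cF_x\subset\bL_x\otimes B_I$ with $|v|\le c_0|\bar v|$.
\item If $\sigma\in\cN_x$ and $\|\sigma\|=1$, then $c_0^{-1}\le|\psi(\sigma)|\le c_0$, and $\sigma=\theta(v)$ for some $v\in\xi^w\cF_x$ with $|v|\le c_0$.
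\end{enumerate}
\end{lemma}
\begin{proof}
Cover $\bar S$ by finitely many affinoids with toric charts on which $\cV$ has a basis $(e_i)$ adapted to its filtration. Over each, take a log affinoid perfectoid cover over $\mathbb{C}_p$, with ring $R$, that dominates the toric tower and trivializes $\bL$. There $\cO\bB_{\dR,\log}^+$ is a power series ring over $\bB_\dR^+$ \cite[\S2.3]{DLLZ}. Setting the variables to zero in the comparison isomorphism gives a filtered isomorphism $\cV\otimes\bB_\dR(R)\cong\bB_\dR(R)^r$. Over $S$ it identifies $\cV\otimes\bB_\dR^+$ with $\Xi$.

On graded pieces, we see that $\cN\otimes R$ is a direct summand of $R^r$, including along the boundary. Hence $\|\cdot\|$ is comparable to a model metric on $\cN$. Choose $v_i\in\bB_I(R)^r$ congruent to $\xi^we_i$ modulo $\xi^{w+1}$. Every $x\in S(C)$ lifts to one of the covers, and the $v_i(x)\in\xi^w\cF_x$ are lifts of the $e_i(x)$ of bounded norm. Both claims follow.
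\end{proof}

\section{Decompletion on a circle}\label{sec:circle}

\begin{definition}
An \emph{$n$-framed bundle} on $A[\ell]$ is a locally free $\bB_I$-module $\cF$ of rank $r$ with the following data. There is a finite open cover by \emph{patches}, one of which contains $T$. On each patch, $\cF$ is the module of a de Rham pair $(\bL_i,\Xi_i)$, and $\bL_i/p^n$ is given a basis, called the \emph{frame}. In local bases of the $\bL_i$ lifting the frames, the transition matrices lie in $1+p^nM_r(\bB_{J_3}^+)$.
\end{definition}

Write $\cF_{J_s}=\cF\otimes\bB_{J_s}$. The lattices $\bL_i\otimes\bB_{J_s}^+$ glue to a lattice $\cF_{J_s}^+$, and the frames glue to a basis of $\cF_{J_s}^+/p^n$. Congruences refer to this lattice. Bases are written as row vectors. If $\gamma Y=YP$, then $\gamma$ acts on the basis $Yg$ by $g^{-1}P\gamma(g)$.

\begin{lemma}\label{lem:conj}
Let $\Lambda'\subset\Lambda$ be subgroups of $\Z[1/p]$. Let $P$ be a matrix of series with exponents in $\Lambda$, and $P^0$ a constant matrix with $|P^0|\le1$ and $|P-P^0|\le\eps$. Suppose that $h\mapsto q^kP^0h-hP^0$ has an inverse of norm at most $c$ on $M_r(B_*)$ for all $k\in\Lambda\setminus\Lambda'$, and that $c\eps<1$. Then there is $g$ with $|g-1|\le c\eps$ such that $g^{-1}P\gamma(g)$ has exponents in $\Lambda'$ and is within $\eps$ of $P^0$.
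\end{lemma}
\begin{proof}
Let $R$ be the part of $P$ with exponents outside $\Lambda'$. Solve $P^0\gamma(h)-hP^0=-R$ with $|h|\le c|R|$. Then $(1+h)^{-1}P\gamma(1+h)$ differs from $P-R$ by at most $c\eps|R|$. Iterate.
\end{proof}

\begin{lemma}\label{lem:basis}
Let $\cF$ be $n$-framed, with $n\ge7$. Then $\cF_{J_3}(A[\ell]_\infty)$ has a basis congruent to the frame modulo $p^{n-4}$, on which $\gamma$ acts by a matrix $P$ with integer exponents and $|P-1|\le p^{2-n}$. The same holds for $(\bL\otimes\bB_I)(T_\infty)$, where $\bL$ belongs to the patch containing $T$.
\end{lemma}
\begin{proof}
The sheaf $\cF_{J_3}^+$ is $p$-adically complete and free modulo $p$, so its $H^1$ on $A[\ell]_\infty$ is almost zero. Hence $[\varpi]$ times the frame lifts to global sections. Divide these by $[\varpi]$, which divides $p^2$ in $B_I^\circ$. We get a basis congruent to the frame modulo $p^{n-2}$. As $\gamma$ fixes the frame, its matrix is congruent to $1$ modulo $p^{n-2}$. Apply Lemma \ref{lem:conj} with $P^0=1$, $\Lambda'=\Z$ and $c=p^2$. The second case is identical.
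\end{proof}

Let $Y'$ be this basis of $(\bL\otimes\bB_I)(T_\infty)$, and $P'$ its matrix. Let $M$ be the span of $Y'$ over the series with integer exponents, and put
\[\cE=\cF(T_\infty)\cap\xi^{-w}M,\qquad\text{so that }M\subset\cE\subset\xi^{-w}M.\]
The next proposition is where the de Rham condition enters.

\begin{proposition}\label{prop:E}
We have $\nabla_q\cE\subset\cE$. For every $C$-point $x$ of $T_\infty$, the evaluation map $\cE\to\cF_x$ is surjective.
\end{proposition}
\begin{proof}
The ring $\hO(T_\infty)$ is the completed sum of the $z^k\cO(T)$ for $k\in\Z[1/p]\cap[0,1)$. On the summand with $k\neq0$, $\gamma$ acts by a root of unity $\zeta\ne1$.

We first show that $\gamma-1$ is nilpotent on $M/\xi M$. There $\gamma$ acts $\cO(T)$-linearly by $\theta(P')$, so it is killed by the characteristic polynomial $\chi$ of this matrix. Each $\chi(\zeta)$ is a unit, because $|\theta(P')-1|<|\zeta-1|$. So for a vector bundle $\cG$ on $T$, an element of $\cG(T)\otimes\hO(T_\infty)$ killed by $\chi(\gamma)$ lies in $\cG(T)$ and is fixed by $\gamma$. Applying this to the graded pieces of $\bM/\xi\bM$ gives the nilpotence.

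On the part of $(\bL\otimes\bB_I)(T_\infty)$ with non-integer exponents, $\gamma-1$ is bijective, since $|P'-1|<p^{-2}$. Therefore the elements of $(\xi^{-w}\bM/\xi\bM)(T_\infty)$ killed by a power of $\gamma-1$ are exactly those of $\xi^{-w}M/\xi M$. Write $\Xi/\xi\Xi=\cG\otimes\hO$. Since $\xi\bM\subset\xi\Xi$, the image of $\cE$ in $\Xi/\xi\Xi$ is killed by a power of $\gamma-1$, so it lies in $\cG(T)$. Thus $(\gamma-1)\cE\subset\xi\cE=\mu\cE$.

The module $(\Xi/\xi\Xi)(T_\infty)$ is the direct sum of a part on which $\gamma-1$ is nilpotent and a part on which it is bijective. This property passes to extensions, hence to $(\Xi/\xi^{w+1}\Xi)(T_\infty)$. So every element of $\cG(T)$ has a lift there that is killed by a power of $\gamma-1$. Modulo $\xi\bM$, this lift comes from $\cE$. Thus $\cE$ surjects onto $\cG(T)$, and so onto $\cF_x/\xi\cF_x$. Its image in $\cF_x$ also contains $\bL_x\otimes B_I\supset\xi^w\cF_x$, so it is all of $\cF_x$.
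\end{proof}

\section{Unipotence on annuli}\label{sec:unip}

\begin{theorem}\label{thm:unip}
Given $r$, a rational $\ell>0$ and an integer $\nu\ge1$, there is $n\ge\nu$, independent of $C$, such that the following hold for every $n$-framed bundle $\cF$ of rank $r$ on $A[2\ell]$.
\begin{enumerate}
\item $\cF_{J_2}(A[\ell]_\infty)$ has a basis $Y$, congruent to the frame modulo $p^\nu$, on which $\gamma$ acts by a constant unipotent matrix.
\item For every $C$-point $x$ of $T_\infty$ and every $v\in\cF_x$, the section $\tilde v=YY(x)^{-1}v$ lies in $\cF(A[\ell]_\infty)$ and is $\gamma$-invariant modulo $\xi\cF$.
\end{enumerate}
\end{theorem}

By (1), at any $C$-point $x'$ and in bases lifting the frames, we have in $B_{J_2}^r$
\begin{equation}\label{eq:close}
|\tilde v(x')-v|\le p^{-\nu}|v|.
\end{equation}
The proof uses a maximum principle on the Fargues--Fontaine curve with a disc removed.

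\begin{lemma}\label{lem:FF}
Let $h\in B_{J_s}$ and $\eps>0$ satisfy $|h-\varphi h|_{\kappa_i/p}\le\eps$ for $i=1,2$. Then $|h|\le\max(|h|_{y_s},\eps)$.
\end{lemma}
\begin{proof}
Call the right side $\eps'$. By approximation we may assume $h\in B_I[1/\xi]$. Subtract polar terms one at a time, using \eqref{eq:max}. This gives
\[h=h_++\sum_{i\ge1}\tilde a_i\xi^{-i},\qquad h_+\in B_I,\quad|a_i|p^{si}\le|h|_{y_s}.\]
Since $s\ge2$ and $|\xi|_\kappa\ge1/p$, the sum has norm at most $|h|_{y_s}$ on $J_s$.

The convex function $\log\max(|h_+|_\kappa,\eps')$ therefore takes equal values at $\kappa_1/p$ and $\kappa_1$, and equal values at $\kappa_2/p$ and $\kappa_2$. These pairs interlace, so the function is constant. If its value exceeded $\log\eps'$, then $h_+$ would have no zero of radius $1$. It would be a unit on the circle $\kappa=1$, and we would get $|h_+|_{y_s}=|h_+|_1>\eps'$. This is false.
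\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unip}]
For $j\ge0$ put
\[s_j=2+2^{-j},\qquad\ell_j=\ell+\frac{\ell}{j+1},\qquad\eps_j=p^{\,2-n-p^{j-1}(\ell_j-\ell_{j+1})}.\]
Choose $n\ge\nu+7$ so large that
\begin{equation}\label{eq:eps}
p^{(j+4)r^2}\eps_j\le p^{-\nu}\qquad\text{for all }j.
\end{equation}
This is possible because the left side tends to $0$ as $j\to\infty$. In particular $\eps_j^{1/r}<p^{-j}\mu_{s_j}$.

We construct bases $Y_j$ of $\cF_{J_{s_j}}(A[\ell_j]_\infty)$, congruent to the frame modulo $p^\nu$. The matrix $P_j$ of $\gamma$ will have exponents in $p^j\Z$ and satisfy $|P_j-1|\le p^{2-n}$. Let $P_j^0$ be its constant term. Let $\rho_j(y)$ be the spectral radius of $P_j^0-1$ at $y\in J_{s_j}$, and let $\rho_j=\sup_y\rho_j(y)$. We also require
\begin{equation}\label{eq:ind}
\rho_j<p^{1-j}\mu_{s_j}.
\end{equation}
Lemma \ref{lem:basis} gives $Y_0$. Suppose that $Y_j$ is given, and write $s=s_j$. Since $\kappa>1/p$ on $I$, we have $|P_j-P_j^0|\le\eps_j$ on $A[\ell_{j+1}]$.

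\medskip\noindent\emph{Step 1. We have $\rho_j\le\max(\rho_j(y_s),\eps_j^{1/r})$.}

On $T_\infty$, Frobenius acts on the sheaves $\bL\otimes\bB_*$, commutes with $\gamma$ and fixes the frame. Over the circle $\kappa=\kappa_i/p$ we can therefore write $\varphi(Y_j)=Y_j\Phi$ with $|\Phi-1|<1$, and $P_j\gamma(\Phi)=\Phi\varphi(P_j)$. Taking constant terms gives $|P_j^0\Phi^0-\Phi^0\varphi(P_j^0)|\le\eps_j$, with $|\Phi^0-1|<1$. So the coefficients $h_1,\dots,h_r$ of the characteristic polynomial of $P_j^0-1$ satisfy the hypothesis of Lemma \ref{lem:FF}. The claim follows, since $\rho_j(y)=\max_i|h_i|_y^{1/i}$.

\medskip\noindent\emph{Step 2. We have $\rho_j\le p^{-j}\mu_s$.}

Put $N=(P_j^0-1)/\mu$, so that $|N|\le1$. Let $\alpha(y)$ be its spectral radius at $y$, and let $y^*$ be the point $|\cdot|_1$. Suppose that the claim fails. Then $\rho_j=\rho_j(y_s)$ by Step 1. From \eqref{eq:ind} and $|\mu|_1\ge p\mu_s$ we get
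\begin{equation}\label{eq:alpha}
\alpha(y^*)<p^{-j}<\alpha(y_s)<p^{1-j}.
\end{equation}

On $T_\infty$ write $Y_j=Y'g$, where $Y'$ is the basis from Section \ref{sec:circle}. Then $|g-1|<1$ and $P'\gamma(g)=gP_j$. The part $g''$ of $g$ with non-integer exponents satisfies $|(\gamma-1)g''|\le p^{2-n}|g''|$, so it vanishes. Thus for $y\in\{y_s,y^*\}$, both $Z^kY'$ and $Z^kY_j$, with $k\in\Z$, give orthonormal bases of the completed fiber $M_y$. Consider the operator
\[Q=\prod_{0\le i<p^j}(\nabla_q-i_q).\]
By Proposition \ref{prop:E}, $\xi^wQ^hM\subset M$ for all $h$. Apply \eqref{eq:max} to the matrix entries of $\xi^wQ^h$ and take $h$th roots. We find that the spectral radius of $Q$ on $M_{y_s}$ is at most its spectral radius on $M_{y^*}$.

We now compute these radii in the basis $Y_j$. There
\[\nabla_q=\partial+N\gamma+\mu^{-1}(P_j-P_j^0)\gamma,\qquad\partial Z^k=k_qZ^k.\]
Put $\beta=\max(\alpha(y),p^{-j})$. Give coefficient vectors the norm $\max_{0\le i<r}\beta^{-i}|N^iu|$, and give $M_y$ the corresponding supremum norm. This changes norms by a factor of at most $p^{j(r-1)}$. In the new norm, $N$ has norm at most $\beta$ by Cayley--Hamilton, and the third term has norm at most $p^{-j}$ by \eqref{eq:eps}.

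Let $M_{y,i}$ be the part of $M_y$ with exponents congruent to $i$ modulo $p^j$, where $0\le i<p^j$. It is stable under $\nabla_q$, and $\nabla_q-i_q$ has norm at most $\beta$ on it. As $\beta<p^{1-j}$, each other factor $\nabla_q-i'_q$ of $Q$ multiplies norms on $M_{y,i}$ by exactly $|i-i'|$. The product of these numbers is $|(p^j-1)!|$. So the spectral radius of $Q$ is at most $|(p^j-1)!|\,\beta$.

If $\alpha(y)>p^{-j}$, equality holds. Indeed, on $M_{y,0}$ the operator $\nabla_q^h-N^h\gamma^h$ then has norm less than $\beta^h$, while $N^h\gamma^h$ has norm $\beta^h$. By \eqref{eq:alpha}, the spectral radius of $Q$ is strictly larger at $y_s$ than at $y^*$. This is a contradiction.

\medskip\noindent\emph{Step 3. Construction of $Y_{j+1}$, and proof of (1).}

Let $k\in p^j\Z\setminus p^{j+1}\Z$. Everywhere on $J_{s_{j+1}}$ we have $|q^k-1|\ge p^{-j}\mu_{s_{j+1}}>\rho_j$, by Step 2. So all eigenvalues of $h\mapsto q^kP_j^0h-hP_j^0$ have absolute value $|q^k-1|\ge p^{-j-4}$. By Cramer's rule, this map has an inverse of norm at most $p^{(j+4)r^2}$.

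Lemma \ref{lem:conj}, applied on $A[\ell_{j+1}]$, gives $Y_{j+1}=Y_jg_j$ with $|g_j-1|\le p^{(j+4)r^2}\eps_j$. The matrix $P_{j+1}$ has exponents in $p^{j+1}\Z$ and is within $\eps_j$ of $P_j^0$. Hence
\[\rho_{j+1}\le\max(\rho_j,\eps_j^{1/r})\le p^{-j}\mu_{s_j}<p^{-j}\mu_{s_{j+1}},\]
which completes the induction. The $Y_j$ converge over $J_2$ and $A[\ell]$ to a basis $Y$ whose matrix $P$ is constant. The spectral radius of $P-1$ vanishes everywhere, so $P$ is unipotent.

\medskip\noindent\emph{Step 4. Proof of (2).}

Since $B_I\to B_{J_2}$ is isometric, $\bB_I(T_\infty)$ is closed in $\bB_{J_2}(T_\infty)$, and its intersection with $\bB_{J_2}(A[\ell]_\infty)$ is $\bB_I(A[\ell]_\infty)$. As $\cF$ is a direct summand of a free module on $A[\ell]_\infty$, it follows that $\cF(T_\infty)$ is closed in $\cF_{J_2}(T_\infty)$ and
\begin{equation}\label{eq:cont}
\cF(T_\infty)\cap\cF_{J_2}(A[\ell]_\infty)=\cF(A[\ell]_\infty).
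\end{equation}
In particular $\cE$ is closed. Its elements have the form $u=\sum_{k\in\Z}Yu_kZ^k$ with $u_k\in B_{J_2}^r$.

Suppose that the exponents of $u\in\cE$ lie in $p^j\Z$. The operator $p^{-j}\nabla_q$ acts on $u_k$ by $p^{-j}k_q+p^{-j}q^kN$, where now $N=(P-1)/\mu$ is nilpotent. As $h\to\infty$, its $(p-1)p^h$th power tends to $0$ if $p^{j+1}\mid k$ and to $1$ otherwise, uniformly in $k$. So the part of $u$ with exponents in $p^{j+1}\Z$ lies in $\cE$. Repeating this shows that $Yu_0\in\cE$ for every $u\in\cE$. Applying it to $Z^{-k}u$ gives $Yu_k\in\cE$ for all $k$.

By Proposition \ref{prop:E} we can choose $u\in\cE$ with $u(x)=v$. Then $\tilde v=\sum_kYu_kZ(x)^k$ lies in $\cE$, and so does $\nabla_q\tilde v$. By \eqref{eq:cont}, both lie in $\cF(A[\ell]_\infty)$.
\end{proof}

\section{Constancy on sets of small diameter}\label{sec:small}

Fix a Hodge datum and a quasi-compact open $X_0\subset X'^{\an}$, and put $S_0=\pi^{-1}(X_0)$. For a map $f$ from a curve to $S$, we use the same letters $\bL,\cF,\cN$ for the pullbacks.

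\begin{proposition}\label{prop:small}
For every $n$ there is $\eps\in(0,1)$ with the following property. Let $V$ be a smooth connected rigid curve over $C$, let $x\in V(C)$, and let $f:V\to S_0$ be such that $\pi f(V)$ has diameter at most $\eps$.
\begin{enumerate}
\item $\bL/p^n$ is constant on $V$. Fix a frame, and use bases of $\bL$ lifting it.
\item There is an isomorphism $\cF_x\otimes_{B_I}\bB_I\to\cF$ with matrix in $1+p^nM_r(\bB_{J_3}^+)$.
\item Let $x'\in V(C)$, and let $\sigma\in\cN_x$ and $\sigma'\in\cN_{x'}$ have norm $1$. Viewing them in $C^r$, we have $|\psi(\sigma)-\psi(\sigma')|\le c_0\max(p^{-n},|\sigma-\sigma'|)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a log resolution $W\to S\times S$ of $S\times_{X'}S$ that is an isomorphism elsewhere. The preimage $\Sigma$ of $S\times_{X'}S$ is a union of smooth divisors $\Sigma_i$. Let $W_\eps$ be the quasi-compact open of points over $S_0\times S_0$ whose two images in $X'$ have distance at most $\eps$. Every open neighborhood of the part of $\Sigma$ over $S_0\times S_0$ contains some $W_\eps$. We will shrink $\eps$ several times.

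Put $\bH=\mathcal{H}om(\pr_1^*\bL,\pr_2^*\bL)$. As $\bL$ comes from $X'$, this has a canonical section $\iota$ over $\Sigma$. Fix $\nu$ large compared with $n$ and $w$. The section $\iota$ modulo $p^\nu$ extends to $W_\eps$ for small $\eps$. We write $\tilde\iota$ for any local lift of this extension to $\bH$.

\medskip\noindent\emph{Step 1. A horizontal section.}
By functoriality, $\iota$ gives a horizontal section of $D_\dR(\bH)$ on each $\Sigma_i$, and these agree on intersections. By \cite[Theorem 1.18]{Kie}, the relevant part of $\Sigma_i$ is covered by finitely many opens $\Sigma'\times\sD$ of $W^\an$, with $\Sigma'\subset\Sigma_i$ affinoid. After shrinking the discs, Cauchy's existence theorem shows that the connection is pulled back from $\Sigma'$. So the section extends horizontally.

Shrink further, so that each connected component of $\Sigma_j\cap(\Sigma'\times\sD)$ meets $\Sigma'$. Then each extension restricts to $\iota$ on all of $\Sigma$ within its domain. Two extensions agree on every connected component of their overlap that meets $\Sigma$, and the other components miss $W_\eps$ for small $\eps$. We obtain a horizontal section on $W_\eps$. It defines a map $\tau:\pr_1^*\Xi\to\pr_2^*\Xi$, which is a section of $\xi^{-w}\bH\otimes\bB_\dR^+$ equal to $\iota$ on $\Sigma$. Exchanging the factors gives its inverse.

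\medskip\noindent\emph{Step 2. Convergence at each point.}
Shrink the discs so that $\bH/p^{n'}$ is constant on them, where $n'$ is given by Theorem \ref{thm:unip} for rank $r^2$, $\ell=1/2$ and $\nu$. Consider the disc $\sD$ over a geometric point of $\Sigma'$. Apply the theorem to a Tate twist of $\bH$ on the annulus $p^{-2}\le|z-p|\le1$, with a single patch. The central circle $T$ contains the disc $|z|<1/p$. Take $x$ above $z=0$ and $v=\iota(0)$.

The connection is trivial on $\sD$, so $\bH\otimes\bB_\dR$ is constant there. Its sections on $T_\infty$ that are killed by a power of $\gamma-1$ are therefore constant. Hence $\tilde v=\tau$ on $T_\infty$.

Over the circle $\kappa=\kappa_1/p$, the section $\varphi(\tilde v)-\tilde v$ is also killed by a power of $\gamma-1$. So it has constant coordinates in the basis $Y$. It vanishes at $x$, hence everywhere. Thus the values of $\tilde v$ are sections on the Fargues--Fontaine curve, with a pole only at $\xi=0$.

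We conclude that for small $\eps$, the value of $\tau$ at every rank one geometric point of $W_\eps$ lies in $\bH\otimes t^{-w}B^{\varphi=p^w}$. By \eqref{eq:close}, it satisfies $|\xi^w(\tau-\tilde\iota)|\le p^{-\nu}$ on $I$.

\medskip\noindent\emph{Step 3. Convergence in the family.}
We use the fundamental exact sequence of pro-\'etale sheaves \cite[\S II.2]{FS}
\[0\to\Q_p\to t^{-w}\bB^{\varphi=p^w}\to t^{-w}\bB_\dR^+/\bB_\dR^+\to0.\]
Locally there is a section $\tau'$ of $\bH\otimes t^{-w}\bB^{\varphi=p^w}$ with the same polar part as $\tau$. The entries of $\tau-\tau'$ lie in $\bB_\dR^+$, and by Step 2 their values at all points lie in $\Q_p$. Applying $\theta$ shows that these values vary continuously, so the entries are sections of $\Q_p$. Hence $\tau$ is a section of $\xi^{-w}\bH\otimes\bB_I$.

The same holds for $\tau^{-1}$, so $\tau$ is an isomorphism $\pr_1^*\cF\to\pr_2^*\cF$. The spectral norm on $\bB_I$ is computed pointwise. So if $\nu$ was chosen large enough, then $\tau-\tilde\iota\in p^n\bH\otimes\bB_{J_3}^+$.

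\medskip\noindent\emph{Step 4. The coordinates.}
Along $\Sigma$, the map $\iota$ matches the two lines $\cN$. It also matches the maps $\psi$. It suffices to check this on the fiber of $\pi$ over a classical point. On a resolution of each component of that fiber, $\bL$ is pulled back from the point, so $\cN$ has a constant generator $\sigma$. The regular function $\psi(\sigma)$ is constant, since the fiber is proper and connected.

For $\sigma\in\pr_1^*\cN$ and $\sigma'\in\pr_2^*\cN$ of norm $1$, the tensor
\[(\tilde\iota\sigma)^{\otimes e}\otimes\psi(\sigma')-\sigma'^{\otimes e}\otimes\psi(\sigma)\]
therefore has norm at most $c_0p^{-\nu}$ along $\Sigma$. By continuity it has norm at most $c_0p^{-n}$ on $W_\eps$ for small $\eps$. Looking at a coordinate of $\sigma'^{\otimes e}$ of absolute value $1$ gives the inequality in (3).

\medskip
Finally, if $\pi f$ is nonconstant, then $(f(x),f):V\to S\times S$ lifts to $W_\eps$, and we pull everything back. If $\pi f$ is constant, we use $\iota$ itself.
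\end{proof}

\section{Annuli with holes}\label{sec:holes}

\begin{definition}
An \emph{$\eps$-map} on an annulus $A$ consists of the following.
\begin{itemize}
\item Finitely many disjoint closed discs $D_j\subset A$, called \emph{holes}.
\item In each hole, the complement $D_j^*$ of finitely many maximal open subdiscs, called the \emph{rim}.
\item A map $f:U\to S$, where $U=A\setminus\bigcup_j(D_j\setminus D_j^*)$, such that $f(D_j^*)\subset S_0$ and $\pi f(D_j^*)$ has diameter at most $\eps$ for all $j$.
\end{itemize}
\end{definition}

Each hole lies in a single circle $|z|=\rho$, so all but finitely many such circles lie in $U$. Any map $A\to S$ is an $\eps$-map without holes, even if $X_0$ is empty.

\subsection{The general estimate}

\begin{lemma}\label{lem:coords}
Given $\ell>0$ and $\eta\in(0,1)$, there are $n$ and $\eps\in(0,1)$ with the following property. Let $f$ be an $\eps$-map on $A[2\ell]$ such that $T\subset U$ and $f^*\bL/p^n$ is constant. Then on $U\cap A[\ell]$ the map $\pi f$ has a vector $g$ of analytic homogeneous coordinates with $c_0^{-1}\le|g(z)|\le c_0$.

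Moreover, $g$ varies by at most $\eta$ on every connected open $V$ such that $f(V)\subset S_0$ and $\pi f(V)$ has diameter at most $\eps$. In particular, the principal parts of $g$ are bounded by $\eta$.
\end{lemma}
\begin{proof}
Choose $\nu$ with $c_0^2p^{-\nu}\le\eta$, then $n$ by Theorem \ref{thm:unip}, then $\eps$ by Proposition \ref{prop:small}. Choose a frame on $U$ and points $x_j\in D_j^*$. On $D_j$, take the constant de Rham pair given by the fiber at $x_j$, with the induced frame. Proposition \ref{prop:small}(2) glues its module to the one on $U$ along $D_j^*$. The result is an $n$-framed bundle on $A[2\ell]$.

Take $x$ in $T_\infty$. By Lemma \ref{lem:bounded} there is $v\in\xi^w\cF_x$ with $|v|\le c_0$ and $\|\theta v\|=1$. The section $\tilde v$ lies in $\xi^w\cF$ and is $\gamma$-invariant modulo $\xi^{w+1}\cF$. So $\sigma=\theta(\tilde v)$ descends to an analytic section of $\cN$ on $U\cap A[\ell]$. By \eqref{eq:close} and \eqref{eq:max},
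\[|\sigma(z)-\theta v|\le c_0p^{-\nu}<1.\]
Hence $\|\sigma(z)\|=1$ for all $z$. Put $g=\psi(\sigma)$, and apply Lemma \ref{lem:bounded}(2) and Proposition \ref{prop:small}(3). The last assertion follows by taking $V=D_j^*$.
\end{proof}

\begin{proposition}\label{prop:key}
There are $\eps\in(0,1)$ and $\ell_0$ such that the following holds for every $\ell\ge1$ and every $\eps$-map on $A[\ell+\ell_0]$. The set $\pi f(U\cap A[\ell])$ lies in one residue disc, and $\pi f(U\cap A[1])$ has diameter at most $\max(\eps,p^{1-\ell})$.
\end{proposition}
\begin{proof}
Put $\eta=1/(2c_0)$, and choose $\ell_1\ge1$ with $c_0p^{1-\ell_1}\le\eta$. Let $n$ and $\eps$ be given by Lemma \ref{lem:coords} for $\ell_1$ and $\eta$. In the situation of that lemma, $g$ is within $\eta$ of a Laurent series bounded by $c_0$ on $A[\ell_1]$. This series varies by at most $\eta$ on $A[1]$. Since $|g|\ge2\eta$, the set $\pi f(U\cap A[1])$ lies in one residue disc.

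Let $h$ be the order of $\mathrm{GL}_r(\Z/p^n)$. Consider any $\eps$-map on $A[2\,h!\,\ell_1+\ell(h)]$ with $T\subset U$. The sheaf $f^*\bL/p^n$ is constant on the rims, so it extends across the holes. By Theorem \ref{thm:lut}, its pullback under $z\mapsto z^{h!}$ is constant on $A[2\ell_1]$. The pullback of $f$ is again an $\eps$-map. So once more $\pi f(U\cap A[1])$ lies in one residue disc.

Put $\ell_0=2\,h!\,\ell_1+\ell(h)+1$. After rescaling $z$, we may apply this conclusion around every circle of $A[\ell]$ that lies in $U$. The resulting sets overlap and cover $U\cap A[\ell]$, which gives the first claim.

Now use affine coordinates on the residue disc. Their pullbacks to $U\cap A[\ell]$ are bounded by $1$, and their principal parts are bounded by $\eps$. The remaining Laurent series vary by at most $p^{1-\ell}$ on $A[1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:annulus}]
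By Lemma \ref{lem:data}, it suffices to treat $\pi f$ for a map $f$ to one of the varieties $S$. Use Proposition \ref{prop:key} without holes, and put $\lambda=p^{\ell_0+1}$. Then $\pi f$ maps the middle region $\lambda\rho\le|z|\le1/\lambda$ into one residue disc. Its affine coordinates are Laurent series bounded by $1$ there. This gives the estimate, with constant $\lambda$, for two points of the middle region.

If $\rho=0$, these series are power series, so $\pi f$ extends across $0$. It follows that a map from a disc of radius $R$ is $\lambda/R$-Lipschitz.

Now suppose that $|z|>1/\lambda$. If $|z-z'|<|z|$, apply the last statement to the discs around $z$ of radius less than $|z|$. This gives the estimate with constant $\lambda^2$. If $|z-z'|\ge|z|$, then $\lambda|z-z'|\ge1$ and there is nothing to prove. The case $|z|<\lambda\rho$ is symmetric.
\end{proof}

\subsection{Deep level in the Shimura case}

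In this subsection $S=X'$ is a component of a Shimura variety.

\begin{lemma}\label{lem:deep}
There is $\rho_0\in(0,1)$ such that for every $\delta>0$ there is $n$ with the following property. If $f$ maps the open unit disc to $S_0$ and $f^*\bL/p^n$ is constant, then the image of the disc $|z|<\rho_0$ has diameter at most $\delta$.
\end{lemma}
\begin{proof}
On a quasi-compact tube around the diagonal of $S_0\times S_0$, consider the composite
\[\omega:\pr_1^*F^{1-w}\cV\to\pr_2^*\cV\to\pr_2^*\cN,\]
where the first map is parallel transport. It vanishes on the diagonal, and its normal derivative is the Kodaira--Spencer map. By Lemma \ref{lem:data}, we can shrink the tube so that $\omega$ vanishes only on the diagonal. By quasi-compactness, $d(x,x')\le\delta$ as soon as $\omega(x,x')$ is small enough.

By Theorem \ref{thm:annulus}, there is $\rho_0$ independent of $f$ such that $(f(0),f)$ maps the disc $|z|\le p\rho_0$ into the tube. Given $\nu$, take $n$ large and argue as in Step 2 of Proposition \ref{prop:small}. On a circle containing the disc $|z|<\rho_0$, the parallel transport of $v\in\cF_0$ is the section $\tilde v$ of Theorem \ref{thm:unip}.

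Let $\bar v\in F^{1-w}\cV_{f(0)}$ have norm at most $1$, and lift it to $v$ by Lemma \ref{lem:bounded}(1). Then $\theta v=0$. So \eqref{eq:close} gives $\|\omega(\bar v)\|=|\theta\tilde v|\le c_0p^{-\nu}$ on $|z|<\rho_0$. This is small enough for large $\nu$.
\end{proof}

\begin{proposition}\label{prop:deep}
For every rational $\ell>0$ there are $\eps\in(0,1)$ and $n$ with the following property. Let $f$ be an $\eps$-map on $A[10\ell]$ with values in $S_0$, such that $T\subset U$ and $f^*\bL/p^n$ is constant. Then $f(U\cap A[\ell])$ has diameter at most $\eps$.
\end{proposition}
\begin{proof}
Choose $c\ge1$ with $kp^{-k\ell}\le c\rho_0$ for all $k\ge1$. By a \emph{test disc} we mean a disc $|z-z_0|<\rho_0|z_0|$ such that the circle $|z|=|z_0|$ lies in $U$.

Let $h$ be a function on $U\cap A[\ell'+2\ell]$ whose principal parts are at most $\eta_1$, and which varies by at most $\eta_2$ on test discs. We claim that $h$ varies by at most $\max(\eta_1,c\eta_2)$ on $U\cap A[\ell']$. On each circle in its domain we have $|zh'|\le\eta_2/\rho_0$, by Cauchy's estimate. Since $|k|\ge1/|k|_\infty$, the $k$th term of the Laurent series $h_0$ is bounded on that circle by $\max(\eta_1,|k|_\infty\eta_2/\rho_0)$ for $k\ne0$. Use one circle of radius at least $p^{\ell'+\ell}$ and one of radius at most $p^{-\ell'-\ell}$. The claim follows.

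Apply Lemma \ref{lem:coords} with $5\ell$ and $\eta=1/(2cc_0)$. This fixes $\eps$. Increase $n$ so that Lemma \ref{lem:deep} holds with $\delta=\eps/c$. Then test discs have images of diameter at most $\eps/c$. The claim applies to $g$ with $\eta_1=\eta_2=\eta$, and shows that $f(U\cap A[3\ell])$ lies in one residue disc. It then applies to the affine coordinates, with $\eta_1=\eps$ and $\eta_2=\eps/c$.
\end{proof}

\section{The extension theorem in dimension one}\label{sec:one}

\begin{theorem}\label{thm:one}
Theorems \ref{thm:main}(2) and \ref{thm:level} hold for $m=1$.
\end{theorem}
\begin{proof}
Write $E=E_1$. The curve $\sD\setminus E$ is connected. By Lemma \ref{lem:data}, we may assume that $f$ maps it to $S_0$ for a Hodge datum, and it suffices to extend $\pi f$. There are $\eps\in(0,1)$ and $0<\ell'<\ell$, independent of $f$, with the following property.
\begin{quote}
$(*)$ If a restriction of $f$ is, in some coordinate on $\PP^1$, an $\eps$-map on $A[\ell]$ with $T\subset U$, then $\pi f(U\cap A[\ell'])$ has diameter at most $\eps$.
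\end{quote}
In general this follows from Proposition \ref{prop:key}. In the situation of Theorem \ref{thm:level}, Proposition \ref{prop:deep} allows $\ell$ to be arbitrarily small. We show that any $\lambda>p^{2\ell}$ works.

For a closed disc $D\subset\sD$, let $D^*$ be the complement of the finitely many maximal open subdiscs that meet $E$. Call $D$ \emph{good} if $\pi f(D^*)$ has diameter at most $\eps$. Any two discs are nested or disjoint. So a compact set covered by good discs is covered by finitely many disjoint ones among them.

\medskip\noindent\emph{Step 1. Every point of $E$ lies in arbitrarily small good discs.}

Fix $0<s_0\le1$. Let $P$ be the compact set of points of $E$ that lie in no good disc of radius at most $s_0$. Suppose that $x\in P$ and $0<s\le s_0$, and that the annulus $s/\lambda\le|z-x|\le s$ misses $P$.

Cover the intersection of this annulus with $E$ by finitely many disjoint good discs of radius at most $s_0$. None of them contains $x$, so each lies in a circle around $x$. Choose $\rho\in|C^\times|$ with $s/\lambda\le\rho p^{-\ell}$ and $\rho p^{\ell}\le s$, such that the circle $|z-x|=\rho$ meets none of them. With these discs as holes, $(*)$ shows that the image of this circle has diameter at most $\eps$. So the disc $|z-x|\le\rho$ is good, contrary to $x\in P$.

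Thus $P$ is empty or $\lambda$-uniformly perfect. By hypothesis it is empty.

\medskip\noindent\emph{Step 2. If $D_0$ is good, then $\pi f(D_0\setminus E)$ has diameter at most $\eps$.}

Let $D^\circ$ be a maximal open subdisc of $D_0$ that meets $E$, and let $z_0\in D^\circ\setminus E$. By Step 1, we can cover $E\cap D^\circ$ by disjoint good discs $D_1,\dots,D_k\subset D^\circ$ that avoid $z_0$. Choose a coordinate $u$ on $\PP^1$ whose zero and pole lie in $D^\circ$, outside these discs and away from $z_0$.

In this coordinate, $\PP^1\setminus D^\circ$ is a closed disc, and $D_0^*$ is the complement in it of finitely many maximal open subdiscs. Regard it as one more hole, with rim $D_0^*$. Then $f$ gives an $\eps$-map on every annulus centered at $u=0$. Apply $(*)$ around every circle that meets no hole. The resulting sets overlap, and $d$ is ultrametric. Hence $\pi f(z_0)$ is within $\eps$ of $\pi f(D_0^*)$, as required.

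\medskip
Cover $E$ by good discs. On each of them $\pi f$ has bounded affine coordinates by Step 2, so it extends by Lemma \ref{lem:riemann}. The extension takes values in $X$, because $X_0(C)$ is closed in $X^\BB(C)$.

It remains to prove the assertions about dimension. Let $P$ be $\lambda$-uniformly perfect, and let $\lambda'>\lambda$. Every closed ball of radius $s\le s_0$ centered in $P$ contains two disjoint closed balls of radius $s/\lambda'$ centered in $P$. Iterate this, and give mass $2^{-k}$ to each ball of the $k$th generation. The mass distribution principle shows that $P$ has dimension at least $\log2/\log\lambda'$. Let $\lambda'$ tend to $\lambda$.

For the last sentence of Theorem \ref{thm:level}, choose $\lambda$ so close to $1$ that $\log2/\log\lambda$ exceeds the given dimension. A map to a finite \'etale cover of $X$ that trivializes $\bV/p^n$ then extends as a map to $X$. The lift to the cover extends by Lemma \ref{lem:riemann}.
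\end{proof}

\section{The extension theorem in higher dimensions}\label{sec:higher}

Because the estimates are uniform, we can treat one variable at a time.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:level}]
Fix all variables but one. In the situation of Theorem \ref{thm:main}(1), the resulting map is $c$-Lipschitz by Theorem \ref{thm:annulus}. In the other cases it extends to a map $\sD\to X^\an$ by Theorem \ref{thm:one}, so it is again $c$-Lipschitz. Since $d$ is ultrametric, $f$ is $c$-Lipschitz on the $C$-points of the whole product.

Write the domain as $(\sD\setminus E_1)\times V$, and view $f$ as a map to projective space. Cover $E_1$ by finitely many disjoint closed discs $D$ of radius less than $1/c$. For each $D$, choose $z_0\in D\setminus E_1$. Cover $V$ by affinoids $V'$ on which $f(z_0,\cdot)$ takes values in a standard chart $\{|x_i|\le|x_j|\text{ for all }i\}$.

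For $z\in D\setminus E_1$, the points $f(z,v)$ and $f(z_0,v)$ lie in the same residue disc. So $f$ maps $(D\setminus E_1)\times V'$ to the same chart, and it extends to $D\times V'$ by Lemma \ref{lem:riemann}. These extensions are unique, so they glue to a map on $\sD\times V$. It is still $c$-Lipschitz, by continuity.

Repeat this for the remaining variables. The resulting map on $\sD^m$ takes values in $X^\BB$. If $f$ takes values in $X_0$, then so does its extension, since $X_0(C)$ is closed.
\end{proof}

\end{document}
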